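\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand{\CH}{\mathcal{CH}^+}
\newcommand{\Hp}{\mathcal{H}^+}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Sph}{\mathbb{S}^2}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Linear instability of the Cauchy horizon of extremal Kerr spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

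\begin{abstract}
We prove that linear scalar waves on extremal Kerr which arise from generic smooth and compactly supported data have infinite local energy at the Cauchy horizon. The same holds on every extremal Kerr--Newman spacetime with $|a|>M/2$. On extremal Kerr we also obtain the corresponding blow-up for the Teukolsky equations of spin $+1$ and $+2$. Hence the $H^1$ regularity known for Cauchy horizons of non-rotating extremal black holes does not survive rapid rotation. No decay or boundedness in the exterior is assumed. We also construct solutions whose singularity can be computed exactly, and which show that the rate is sharp.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction}
Rotating and charged black holes contain a Cauchy horizon, beyond which the evolution is not determined by the initial data. Christodoulou's formulation of strong cosmic censorship predicts that generic perturbations cannot be continued across this horizon with locally square integrable first derivatives. The linear version of the conjecture asks whether generic solutions of
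\begin{equation}\label{wave}
\Box_g\psi=0
\end{equation}
fail to lie in $H^1_{\rm loc}$ at the Cauchy horizon.

For sub-extremal black holes they do, because of the exponential blue-shift. That mechanism disappears when the surface gravity vanishes, and the existing theorems on extremal interiors all establish \emph{finiteness} of the local energy. They require symmetry or slow rotation, and so they leave open the case of general waves on extremal Kerr, the extremal member of the vacuum family. In this article we settle that case: the local energy is generically infinite.

\subsection{The Cauchy horizon of sub-extremal black holes}
Solutions of \eqref{wave} are bounded and continuous up to the Cauchy horizon of sub-extremal Kerr \cite{Fr,Hi}. Generic blow-up of the local energy was proved by Luk and Oh \cite{LO} on Reissner--Nordstr\"om. For Kerr see Luk--Sbierski \cite{LS}, Dafermos--Shlapentokh-Rothman \cite{DS} and Ma--Zhang \cite{MZ}. The Teukolsky equation was treated by Sbierski \cite{Sb} and Gurriaran \cite{Gu1}. For the Einstein vacuum equations we refer to \cite{DL,Gu2,LS2}.

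\subsection{Related works on extremal black holes}
\subsubsection{The exterior}
Aretakis proved decay for axisymmetric waves on extremal Kerr and discovered the growth of transversal derivatives along extremal event horizons \cite{Ar1,Ar2}. On extremal Reissner--Nordstr\"om, Angelopoulos, Aretakis and Gajic obtained sharp linear asymptotics \cite{AAG1} and global existence for nonlinear waves \cite{AAG}. Fang, Giorgi and Wan \cite{FGW} recently proved decay without symmetry on slowly rotating extremal Kerr--Newman.

Much less is known about non-axisymmetric waves on extremal Kerr; see the survey \cite{Da}. Mode stability is due to Teixeira da Costa \cite{TdC}. A $v^{-1/2}$ tail along the event horizon was predicted by Casals, Gralla and Zimmerman \cite{CGZ}, and derived by Gajic \cite{Ga3} under a global integrability assumption.

\subsubsection{The interior}
Gajic \cite{Ga1} showed that waves on extremal Reissner--Nordstr\"om extend across the Cauchy horizon in $C^0\cap H^1_{\rm loc}$. Assuming suitable decay along the event horizon, he proved the same for axisymmetric waves on extremal Kerr--Newman, and for general waves when the rotation is slow \cite{Ga2}. Gajic and Luk \cite{GL} proved a nonlinear result of this kind in spherical symmetry, in agreement with the numerics of \cite{MRT}.

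\subsection{The main theorems}
\subsubsection{Notation}
We consider extremal Kerr--Newman with mass $M=1$ and rotation parameter $0<a\le1$, which is no loss of generality if $a\neq0$. Extremal Kerr is the case $a=1$. We set
\[
x\doteq r-1,\qquad y\doteq 1-r,\qquad \sigma\doteq1+a^2,\qquad \rho^2\doteq r^2+a^2\cos^2\theta .
\]
In ingoing coordinates $(v,r,\theta,\varphi)$ on $\mathcal M\doteq\mathbb R\times[\frac12,\infty)\times\Sph$ the inverse metric is
\[
\rho^2g^{-1}=x^2\partial_r^2+2\big[(r^2+a^2)\partial_v+a\partial_\varphi\big]\partial_r+\partial_\theta^2+\Big(a\sin\theta\,\partial_v+\frac{\partial_\varphi}{\sin\theta}\Big)^2 .
\]
The event horizon is $\Hp=\{r=1\}$. We write $d\Omega$ for the standard measure on $\Sph$.

For a function $\psi$ of spin weight $s$, the Teukolsky equation \cite{Te} in a frame regular on $\Hp$ reads
\begin{equation}\label{teuk}
\cT\psi\doteq x^2\partial_r^2\psi+2\big[(1-s)x+(r^2+a^2)\partial_v+a\partial_\varphi\big]\partial_r\psi+(2-4s)r\partial_v\psi+(s^2-s-\cA)\psi=0,
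\end{equation}
where
\[
\cA\doteq-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\frac{(-i\partial_\varphi+s\cos\theta)^2}{\sin^2\theta}+s^2-a^2\sin^2\theta\,\partial_v^2-2a\partial_v\partial_\varphi+2ias\cos\theta\,\partial_v .
\]
For $s=0$ we have $\cT=\rho^2\Box_g$. \emph{Throughout the article we assume that either $s=0$ and $\frac12<a\le1$, or $s\in\{1,2\}$ and $a=1$.}

In the interior $\{r<1\}$ we also use the outgoing coordinates $(u,r,\theta,\tilde\varphi)$, where
\[
u\doteq v-2\Big(x+2\log y-\frac\sigma x\Big),\qquad \tilde\varphi\doteq\varphi+\frac{2a}{x}.
\]
In these coordinates the metric extends smoothly to a second hypersurface $\{r=1\}$, the inner horizon. The null vector field $Y\doteq\partial_r=-\partial_y$ of the outgoing chart is transversal to it. We set
\[
\phi\doteq x^{-2s}\psi .
\]
This is the field in the Kinnersley frame, which is regular at the inner horizon. For $s=1$ and $s=2$ it represents the extreme component of the Maxwell field and of the linearized Weyl curvature, respectively.

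Let
\begin{equation}\label{tau}
\tau\doteq v-x,\qquad \tilde\tau\doteq u+x=\tau-4\log y-\frac{2\sigma}y,\qquad u_\Sigma\doteq4\log2-4\sigma .
\end{equation}
We pose data $(\psi_0,\psi_1)=(\psi,\partial_v\psi)|_\Sigma$ on the spacelike, asymptotically flat hypersurface $\Sigma\doteq\{\tau=0\}$. They determine the solution in
\[
\cR\doteq\{\tau\ge0\}\cap\big(\{r\ge1\}\cup\{r<1,\ \tilde\tau<u_\Sigma\}\big);
\]
see Lemma \ref{lem:exp}. We denote by $\CH$ the part $\{u<u_\Sigma\}$ of the inner horizon. It is a piece of the Cauchy horizon of $\Sigma$ emanating from timelike infinity.

Finally, let $j\doteq1$ if $s=0$, and $j\doteq0$ if $s\in\{1,2\}$. For $u_1<u_2<u_\Sigma$ we define
\[
\cU\doteq\{u_1\le u\le u_2,\ 0<y<\tfrac12\},\qquad
E[\psi](u_1,u_2)\doteq\int_{\cU\cap\cR}\big|y^{s+j-1}Y^j\phi\big|^2\,du\,dy\,d\Omega .
\]
The integrand is $|Y\psi|^2$, $|\phi|^2$ and $|y\phi|^2$ for $s=0,1,2$. In the first two cases it is a component of the regular energy density. For a smooth solution, $E$ can diverge only at $\CH$.

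\subsubsection{Statement of the theorems}
We call a positive integer $m$ \emph{admissible} if
\begin{equation}\label{adm}
\frac{4a^2-1}{\sigma^2}\,m^2>(1+s)m+\frac14 .
\end{equation}
All large $m$ are admissible. For scalar waves on extremal Kerr, \eqref{adm} means $m\ge2$.

\begin{theorem}\label{thm:main}
Consider smooth data with compact support in $\Sigma\cap\{r>1\}$. For each admissible $m$ there is a non-zero continuous linear functional $\fh_m$ on such data, given by the explicit integral \eqref{hm}, with the following property. If $\psi$ solves \eqref{teuk} in $\cR$ and $\fh_m[\psi]\ne0$ for at least one admissible $m$, then
\[
E[\psi](u_1,u_2)=\infty\qquad\text{for all }u_1<u_2<u_\Sigma .
\]
In particular, for an open and dense set of data, whose complement is a subspace of infinite codimension, the solution of \eqref{wave} is not in $H^1$ near any sphere $\{u=\mathrm{const}\}$ of $\CH$.
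\end{theorem}

The second theorem describes the singularity for particular solutions. The numbers $\omega_0,\delta>0$ and the function $S_0$, which is positive on $(0,\pi)$, depend on $m$ and are defined in Section \ref{sec:ang}.

\begin{theorem}\label{thm:sharp}
For each admissible $m$ there is a smooth solution $\psi$ of \eqref{teuk} on $\mathcal M$, whose data on $\Sigma$ decay with all derivatives faster than any power of $r$, such that as $y\to0$
\begin{equation}\label{asymp}
Y^j\phi=y^{\frac12-s-j-i(2\omega_0+\delta)}\Big[e^{i(m\tilde\varphi-\omega_0u)}S_0(\theta)P(\log y)+O\big(y^{1/2}|\log y|\big)\Big],
\end{equation}
uniformly on $\Sph$ and locally uniformly in $u$. Here $P\not\equiv0$ is continuous and $\pi/\delta$-periodic.
\end{theorem}

For these solutions the integral defining $E$ diverges logarithmically near every point of $\CH$, and it converges after inserting any positive power of $y$. If $s=0$, then $|Y\psi|\lesssim y^{-1/2}$, so $\psi$ extends continuously to $\CH$. The singularity is therefore much weaker than in the sub-extremal case.

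\begin{remark}
We do not prove upper bounds for general solutions, and we make no claim for $a\le\frac12$. In that range the scalar modes responsible for the blow-up do not exist; see Remark \ref{rem:half}.
\end{remark}

\subsection{The main difficulties}
Near $\CH$ one has $y\simeq v^{-1}$. A tail $v^{-1/2}$ on $\Hp$ therefore suggests a term $y^{1/2}$ at $\CH$, which misses $H^1$ only by a logarithm. There are two obstacles to making this into a proof.

The first is that the heuristic is wrong for the largest part of the tail. In the solutions of Theorem \ref{thm:sharp} the tail is a superposition of terms which oscillate in $\log v$ with frequencies $\delta,3\delta,5\delta,\dots$, up to a common shift. The first term is transmitted to $\CH$ with coefficient exactly zero; see Lemma \ref{lem:mellin}. The singularity is caused by the higher harmonics, which come from repeated reflection between the near-horizon region and the far region. (The conditional expansion stated in \cite[Theorem 1.2]{Ga3} lists only the frequencies $\pm\delta$. We do not use it; the harmonics are derived in Proposition \ref{prop:W}.)

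The second is that the arguments of \cite{LO,LS,Sb} rely on decay along $\Hp$. We know of no published result that gives even a polynomial upper bound for non-axisymmetric waves on extremal Kerr, so we cannot take a Fourier transform at real frequencies.

\subsection{Overview and method of proof}
We borrow one observation from \cite{AAG}. By the Couch--Torrence inversion \cite{CT}, a degenerate horizon behaves like a second null infinity. Transversal regularity at the horizon is then a weighted decay statement, and one estimate serves at both ends. We apply this observation to the radial equation at three ends: null infinity, $\Hp$ and $\CH$. In its language, with $L\simeq y^2Y$ and $dv\simeq y^{-2}|dy|$, the scalar energy $E$ is the $u$-integral of the flux $\int|r-1|^{-p}|L\psi|^2\,dv\,d\Omega$ with $p=2$. The estimates of \cite{AAG} are not available on extremal Kerr, and we work at fixed frequency. The main steps are the following.

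\medskip
1. \textbf{(Angular decomposition)} We project onto the lowest spheroidal harmonic with azimuthal number $m$. It is analogous to the spherical mean in \cite{AAG}. See Section \ref{sec:ang}.

\medskip
2. \textbf{(One estimate for three ends)} The radial equation retains a frequency-dependent inversion symmetry, as Couch and Torrence observed for $s=0$. A single pair of lemmas therefore controls its solutions at all three ends. See Section \ref{sec:rad}.

\medskip
3. \textbf{(Log-periodicity at the threshold)} We compute the exterior Wronskian near the superradiant threshold frequency. Its leading term is the matched asymptotics formula of Teukolsky and Press \cite{TP}; see also \cite{CGZ}. We prove it with an error bound in Section \ref{sec:thr}. The idea of detecting a Cauchy horizon singularity at one distinguished frequency comes from the sub-extremal theory \cite{GSNS,LOS,Sb}.

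\medskip
4. \textbf{(Analytic continuation in place of decay)} As in \cite{LO}, we argue by contradiction. Far up in the complex frequency plane, where a crude exponential bound suffices, we derive an identity between the data and an integral of $\psi$ over $\cU$. If $E<\infty$, both sides continue analytically down to the threshold. There a three-term difference operator sends the integral over $\cU$ to zero, but not the harmonic $3\delta$. This proves Theorem \ref{thm:main}; see Section \ref{sec:main}.

\medskip
5. \textbf{(Wave packets)} In Section \ref{sec:sharp} we prove Theorem \ref{thm:sharp} by integrating mode solutions along a contour that passes above the threshold. Singular solutions on sub-extremal Kerr were constructed from scattering data in \cite{DS}.

\medskip
Section \ref{sec:rem} treats other classes of data and the linearized Einstein equations.

\section{Separation of variables and basic estimates}\label{sec:sep}
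We fix an admissible $m$. Constants may depend on $m$. Powers are principal unless an argument is specified.

\subsection{An exponential bound}
\begin{lemma}\label{lem:exp}
Smooth compactly supported data determine a unique smooth solution $\psi$ of \eqref{teuk} in $\cR$. There is a $C_0$ such that $\psi$ and its derivatives of order at most three with respect to $\partial_v,\partial_r,r^{-1}\nabla_{\Sph}$ are $O(e^{C_0\tau})$ in $\cR$.
\end{lemma}
\begin{proof}
For $r\ge\frac12$ we have
\begin{equation}\label{A2}
\rho^2g^{-1}(d\tau,d\tau)=\rho^2g^{-1}(d\tilde\tau,d\tilde\tau)=A_2\doteq x^2-2(r^2+a^2)+a^2\sin^2\theta<0 ,
\end{equation}
and both functions increase along the future null vector $-\partial_r$ of the ingoing chart. By \eqref{tau}, $\tilde\tau-\tau$ increases with $y\in(0,\frac12]$ and equals $u_\Sigma$ at $y=\frac12$. So $\cR$ is bounded in the past by $\Sigma$ and in the future by the spacelike hypersurface $\{\tilde\tau=u_\Sigma\}$, whose energy flux has a favorable sign. The level sets of $\tau$ are uniformly spacelike. The coefficients of $\rho^{-2}\cT$ in the above frame are bounded with all derivatives. The claim follows from the standard energy inequality, Gr\"onwall's lemma and Sobolev embedding.
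\end{proof}

\subsection{The angular equation}\label{sec:ang}
Let $\omega_0\doteq am/\sigma$ be the superradiant threshold. On functions $e^{-i\omega v+im\varphi}S(\theta)$ the operator $\cA$ acts as
\[
\cA_m(\omega)=\cA_m(0)+a^2\omega^2\sin^2\theta-2am\omega+2as\omega\cos\theta .
\]
Since \eqref{adm} implies $m>s$, the self-adjoint operator $\cA_m(0)$ has the simple eigenvalues $\ell(\ell+1)$, $\ell\ge m$. For every $\omega\in\mathbb C$, $\cA_m(\omega)$ is symmetric for the bilinear pairing $\int S_1S_2\sin\theta\,d\theta$.

Let $\Lambda_0$ be the lowest eigenvalue of $\cA_m(\omega_0)$. By Sturm--Liouville theory it is simple, with a normalized eigenfunction $S_0>0$ on $(0,\pi)$. The min-max principle and $2a\omega_0\le m$ give
\[
\Lambda_0\le(m-a\omega_0)^2+m+2as\omega_0\le\frac{m^2}{\sigma^2}+(1+s)m .
\]
By \eqref{adm} we may therefore define
\begin{equation}\label{delta}
\delta\doteq\big(4\omega_0^2-\Lambda_0-\tfrac14\big)^{1/2}>0 .
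\end{equation}

\begin{remark}\label{rem:half}
For $s=0$ the potential in $\cA_m(\omega_0)$ is $(m/\sin\theta-a\omega_0\sin\theta)^2\ge m^2/\sigma^2$. If $a\le\frac12$, the expression under the root in \eqref{delta} is thus negative for every $m$ and every eigenvalue.
\end{remark}

\begin{lemma}\label{lem:ang}
Given $C>0$, there is a simple path which leaves $\omega_0$ vertically, stays in $\{\Im\omega>0\}$ afterwards and ends in $\{\Im\omega>C\}$, with the following property. Near the path there are holomorphic $\Lambda(\omega)$ and $S(\omega,\cdot)$ with $\cA_m(\omega)S=\Lambda S$ and $(\Lambda,S)=(\Lambda_0,S_0)$ at $\omega_0$. The function $Se^{im\varphi}$ is holomorphic with values in the smooth spin-weighted functions.
\end{lemma}
\begin{proof}
Take a disc containing $\omega_0$ and $\omega_0+i(C+1)$. On it $\cA_m(\omega)-\cA_m(0)$ is uniformly bounded. For an integer $n$, the circle of radius $n^2$ about the origin has distance at least $n$ from the spectrum of $\cA_m(0)$. For large $n$ it therefore defines a holomorphic Riesz projection of finite rank whose range at $\omega_0$ contains $S_0$. This reduces the problem to a holomorphic family of matrices \cite[VII.1.3]{Ka}. Outside a discrete set, the eigenvalues and eigenprojections of such a family continue holomorphically with constant multiplicities \cite[II.1]{Ka}. We choose a path that avoids this set after its initial point. On a simply connected neighborhood, the rank one projection obtained from $\Lambda_0$ has a holomorphic non-vanishing section \cite[II.4.2]{Ka}. The last claim is elliptic regularity.
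\end{proof}

We fix such a path with $C=C_0+1$.

\subsection{The radial equation and the Couch--Torrence inversion}\label{sec:rad}
Define
\begin{equation}\label{param}
\lambda\doteq-2i\sigma(\omega-\omega_0),\quad \kappa\doteq2i\omega+s,\quad\kappa'\doteq2i\omega-s,\quad\epsilon\doteq-2i\omega\lambda,\quad\nu\doteq\Lambda+\tfrac14-4\omega^2+\tfrac\epsilon2 .
\end{equation}
We use $\omega$ and $\lambda$ interchangeably as the frequency variable. Note that $\Re\lambda=2\sigma\Im\omega$. A subscript $0$ on $\kappa,\kappa'$ denotes the value at $\lambda=0$, where $\nu=-\delta^2$ and $\epsilon=0$.

Substitution in \eqref{teuk} gives $\cT(e^{-i\omega\tau+im\varphi}S\,g(x))=e^{-i\omega\tau+im\varphi}S\,\cL g$, where
\begin{equation}\label{L}
\cL g\doteq x^2g''+\big[\lambda+2(1-\kappa)x\big]g'+\big[(\kappa-\tfrac12)^2-\nu-2i\omega\kappa'x+\omega^2x^2\big]g .
\end{equation}
On either side of $x=0$ put $z=\lambda/x$ and $g=|x|^{\kappa-1/2}e^{z/2}w$. Then $\cL g=0$ becomes
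\begin{equation}\label{heun}
(z\partial_z)^2w=\Big(\frac{z^2}4-\kappa z+\nu-\kappa'\frac\epsilon z+\frac{\epsilon^2}{4z^2}\Big)w .
\end{equation}
The weight $|x|^{-2\kappa}e^{-z}$ brings $\cL$ to divergence form. Hence, if $w$ solves \eqref{heun}, then $k\doteq|x|^{-\kappa-1/2}e^{-z/2}w$ satisfies
\begin{equation}\label{green}
\frac d{dx}\Big[x^2(kg'-k'g)+(\lambda-2\kappa x)kg\Big]=k\,\cL g\qquad\text{for all }g\in C^2 .
\end{equation}

Write $\bc=(\kappa,\kappa',\nu,\epsilon)$. The inversion $z\mapsto\epsilon/z=-2i\omega x$ exchanges the horizon with infinity. The reflection $z\mapsto-z$ exchanges the exterior with the interior. Both preserve the form of \eqref{heun}, and they replace $\bc$ by
\[
\bc'\doteq(\kappa',\kappa,\nu,\epsilon)\qquad\text{and}\qquad\check\bc\doteq(-\kappa,\kappa',\nu,-\epsilon),
\]
respectively. In the next two lemmas $\bc$ is an arbitrary point of $\mathbb C^4$. The first is the classical theorem on an irregular singular point of rank one whose leading coefficient does not depend on the parameters \cite[Chapter 7, \S\S2--3]{Ol}.

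\begin{lemma}\label{lem:jost}
Equation \eqref{heun} has a unique solution
\[
w(z;\bc)=e^{-z/2}z^{\kappa-1/2}h(z;\bc)
\]
on the Riemann surface of the logarithm with $h\to1$ as $z\to+\infty$. The function $h$ is holomorphic in $(z,\bc)$. It has an asymptotic expansion in powers of $1/z$ in $|\arg z|\le5\pi/4$, locally uniformly in $\bc$.
\end{lemma}

Cauchy's estimates give the following consequence, which we regard as part of the lemma. For $|\arg z|\le\pi$, $|z|$ bounded below and $\bc$ bounded, each $(z^2\partial_z)^nh$ is bounded and uniformly Lipschitz in $\bc$. It has a limit as $z\to\infty$ which does not depend on $\arg z$.

For $\bc_0=(\kappa_0,\kappa_0',-\delta^2,0)$, equation \eqref{heun} reduces to Whittaker's equation, and
\[
w(z;\bc_0)=z^{-1/2}W_{\kappa_0,i\delta}(z).
\]

\begin{lemma}\label{lem:small}
Fix $B\ge1$. Let $|\bc-\bc_0|\le B|\epsilon|$, $|\epsilon|/B\le|z|\le B$ and $|\arg z|\le\pi$. Then
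\begin{align}
w(z;\bc)&=w(z;\bc_0)+O(|\epsilon/z|)\label{small1}\\
&=C_+(\kappa_0)z^{i\delta}+C_-(\kappa_0)z^{-i\delta}+O(|z|+|\epsilon/z|),\qquad C_\pm(\kappa)\doteq\frac{\Gamma(\mp2i\delta)}{\Gamma(\frac12\mp i\delta-\kappa)} .\label{small2}
\end{align}
The same error bounds hold after applying $z\partial_z$. In particular $w$ and $z\partial_zw$ are bounded.
\end{lemma}
\begin{proof}
We work on a ray with the variable $t=\log|z|$. The two functions in \eqref{small1} solve $\ddot w+\delta^2w=Vw$ with potentials $V$ and $V_0$, where
\[
|V|\lesssim|z|+|\epsilon/z|,\qquad |V-V_0|\lesssim|\epsilon/z| .
\]
Thus $\int|V|\,dt\lesssim1$. The function $w(z;\bc_0)$ is bounded by \eqref{whit0}. At $|z|=B$ the Cauchy data of the two functions differ by $O(|\epsilon|)$. Applying \eqref{gron} to their difference between $|z|$ and $B$ gives \eqref{small1}. Then \eqref{small2} follows from \eqref{whit0}.
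\end{proof}

\section{Estimates at the threshold frequency}\label{sec:thr}
From now on $\bc$ is given by \eqref{param}. For small $\lambda$ we have $|\bc-\bc_0|\lesssim|\lambda|\simeq|\epsilon|$, so Lemma \ref{lem:small} applies to each of $\bc,\bc',\check\bc$. We abbreviate $h=h(\cdot\,;\bc)$, $\check h=h(\cdot\,;\check\bc)$ and $\check w=w(\cdot\,;\check\bc)$.

\subsection{The exterior Wronskian}
For $x>0$ define
\[
w_H(x)\doteq w(\lambda/x;\bc),\qquad w_I(x)\doteq w(-2i\omega x;\bc'),\qquad\cW\doteq\{w_H,w_I\},
\]
where $\{w_1,w_2\}\doteq x(w_1\partial_xw_2-w_2\partial_xw_1)$ is independent of $x$. These solutions are ingoing at $\Hp$ and outgoing at infinity, respectively. The functions $w_I$ and $\cW$ are holomorphic along the path of Lemma \ref{lem:ang} where $\Im\omega>0$. Moreover, $w_I$ is holomorphic in a full neighborhood of $\lambda=0$, and $\cW$ is holomorphic for small $\lambda\notin(-\infty,0]$.

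\begin{proposition}\label{prop:W}
There are $\lambda_0>0$, $\eta\in(0,\frac\pi4)$ and non-zero constants $c_0,\varrho$ with the following properties. On the sector
\[
\mathcal S\doteq\{0<|\lambda|\le4\lambda_0,\ |\arg\lambda|\le\tfrac\pi2+\eta\}
\]
we have $\sup|\varrho\lambda^{-2i\delta}|<1$, $\cW\ne0$, and
\begin{equation}\label{Winv}
\frac1{\cW}=R(\lambda)+O(|\lambda|^{1/2}),\qquad R(\lambda)\doteq c_0\sum_{n\ge0}\varrho^n\lambda^{-\beta_n},\qquad\beta_n\doteq(2n+1)i\delta .
\end{equation}
\end{proposition}
\begin{proof}
We evaluate $\cW$ at $x=|\lambda|^{1/2}$. There $\lambda/x$ and $-2i\omega x$ both have size $|\lambda|^{1/2}$, so \eqref{small2} applies to $w_H$ and to $w_I$. With $D_\pm\doteq C_\pm(\kappa_0)C_\pm(\kappa_0')$ we obtain
\[
\cW=2i\delta\Big[D_+(-2i\omega_0)^{i\delta}\lambda^{i\delta}-D_-(-2i\omega_0)^{-i\delta}\lambda^{-i\delta}\Big]+O(|\lambda|^{1/2}).
\]
For integer $s$ and real $t$, the reflection formula gives $|\Gamma(\frac12-s+it)\Gamma(\frac12+s+it)|=\pi/\cosh\pi t$. Hence
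\[
|D_\pm|=\pi^{-1}|\Gamma(2i\delta)|^2\cosh\pi(2\omega_0\pm\delta)\ne0 .
\]
Set $c_0^{-1}\doteq2i\delta D_+(-2i\omega_0)^{i\delta}$ and $\varrho\doteq(D_-/D_+)(-2i\omega_0)^{-2i\delta}$. Then
\[
\cW=c_0^{-1}\lambda^{i\delta}\big(1-\varrho\lambda^{-2i\delta}\big)+O(|\lambda|^{1/2}),\qquad
|\varrho\lambda^{-2i\delta}|=\frac{\cosh\pi(2\omega_0-\delta)}{\cosh\pi(2\omega_0+\delta)}\,e^{2\delta(\arg\lambda-\pi/2)} .
\]
The quotient is less than $1$ because $\omega_0,\delta>0$. We choose $\eta$ and then $\lambda_0$ small, and expand in a geometric series.
\end{proof}

\subsection{The interior kernel}
For $\Re\lambda>0$ and $0<y<\frac12$ define
\[
K(\lambda,y)\doteq y^{\kappa-\kappa_0}e^{-\lambda/(2y)}\check w(\lambda/y),\qquad\text{where }\kappa-\kappa_0=-\lambda/\sigma .
\]
On functions of $\lambda>0$ we introduce the difference operator
\[
\cD F(\lambda)\doteq F(b\lambda)-F(\lambda)+F(\lambda/b),\qquad b\doteq e^{\pi/(3\delta)} .
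\]
It multiplies $\lambda^{in\delta}$ by $2\cos(n\pi/3)-1$. In particular
\begin{equation}\label{Dmult}
\cD\lambda^{\pm i\delta}=0,\qquad\cD\lambda^{-3i\delta}=-3\lambda^{-3i\delta}.
\end{equation}

\begin{proposition}\label{prop:K}
For small $\lambda>0$, $0<y<\frac12$ and $l\in\{0,1\}$ we have
\[
|(y\partial_y)^lK|\lesssim\min\Big(1,\frac y\lambda\Big),\qquad|\cD(y\partial_y)^lK|\lesssim\min\Big(\Big(\frac\lambda y\Big)^{1/2},\frac y\lambda\Big).
\]
\end{proposition}
\begin{proof}
Let $\zeta=\lambda/y$. Then
\[
K=\lambda^{-\lambda/\sigma}\zeta^{\lambda/\sigma-\kappa-1/2}e^{-\zeta}\check h(\zeta).
\]
By Lemma \ref{lem:jost}, $(y\partial_y)^lK=O(e^{-\zeta/2})$ for $\zeta\ge1/b$. This proves both bounds for $y\le\lambda$.

Now let $\lambda\le y<\frac12$. The factor $y^{\kappa-\kappa_0}e^{-\lambda/(2y)}$ is $1+O(\lambda/y)$, and its $y\partial_y$ derivative is $O(\lambda/y)$. It therefore suffices to treat $U\doteq\check w(\lambda/y)$. By Lemma \ref{lem:small}, $U$ and $y\partial_yU$ are bounded. Equation \eqref{heun} for $\check\bc$ reads
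\[
(y\partial_y)^2U+\delta^2U=\big(V_*(y)+O(\lambda/y)\big)U,\qquad V_*(y)\doteq-2i\omega_0\kappa_0'y-\omega_0^2y^2 .
\]
Since $V_*$ does not depend on $\lambda$, the function $Z\doteq\cD U$ satisfies
\[
(y\partial_y)^2Z+\delta^2Z=V_*Z+O(\lambda/y).
\]
By \eqref{small2} and \eqref{Dmult}, $Z$ and $y\partial_yZ$ are $O(\lambda^{1/2})$ at $y=\lambda^{1/2}$. We apply \eqref{gron} in $t=\log y$, starting from this point, and obtain
\[
|Z|+|y\partial_yZ|\lesssim\lambda^{1/2}+\lambda/y\lesssim(\lambda/y)^{1/2}.\qedhere
\]
\end{proof}

\section{Blow-up of the local energy}\label{sec:main}
In this section $\psi$ is a solution whose data are smooth and compactly supported in $\Sigma\cap\{r>1\}$.

\subsection{The functionals $\fh_m$}
In the coordinates $(\tau,x,\theta,\varphi)$ write $\cT=A_2\partial_\tau^2+A_1\partial_\tau+A_0$. Here $A_1,A_0$ are differential operators on $\Sigma$, and $A_2$ is the function in \eqref{A2}. Define
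\begin{gather*}
F_\omega[\psi]\doteq A_2(\psi_1-i\omega\psi_0)+A_1\psi_0,\qquad f_+(x)\doteq\int_{\Sph}F_\omega[\psi]\,Se^{-im\varphi}\,d\Omega,\\
k_+(x)\doteq x^{-\kappa-1/2}e^{-\lambda/(2x)}w_I(x),\qquad\fh(\lambda)\doteq\int_0^\infty k_+f_+\,dx .
\end{gather*}
The support of $f_+$ is compact in $(0,\infty)$. So $\fh$ is holomorphic near the whole path of Lemma \ref{lem:ang}, including $\lambda=0$. We set $\fh_m[\psi]\doteq\fh(0)$, that is,
\begin{equation}\label{hm}
\fh_m[\psi]=(-2i\omega_0)^{-1/2}\int_0^\infty\!\!\int_{\Sph}x^{-\kappa_0-1}W_{\kappa_0',i\delta}(-2i\omega_0x)\,S_0(\theta)e^{-im\varphi}F_{\omega_0}[\psi]\,d\Omega\,dx .
\end{equation}
This functional is continuous. It is non-zero because $A_2$ never vanishes, and being complex linear it is also non-zero on real data when $s=0$. It depends only on the $m$-th azimuthal mode, so the $\fh_m$ are linearly independent. The last sentence of Theorem \ref{thm:main} thus follows from the rest.

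\subsection{An identity across the event horizon}
The solution vanishes near $\Sigma\cap\{r\le1\}$. We may therefore extend $\phi$ by zero to $\cU\cap\{\tau<0\}$. It is then smooth on $\cU$ and vanishes near $y=\frac12$.

\begin{proposition}\label{prop:id}
Suppose that $E[\psi](u_1,u_2)<\infty$. Then for all small $\lambda>0$
\begin{equation}\label{id}
\fh(\lambda)=\cW(\lambda)J(\lambda),
\end{equation}
where $J$ is a finite sum of terms
\begin{equation}\label{J}
\int_{\cU}\mathsf f\;y^{-1/2}\,B(\lambda)\,(y\partial_y)^lK(\lambda,y)\,du\,dy\,d\Omega,\qquad l\in\{0,1\}.
\end{equation}
Here $\mathsf f\in L^2(\cU)$ does not depend on $\lambda$, and $B$ is holomorphic near $\lambda=0$ with values in $L^\infty(\cU)$.
\end{proposition}
\begin{proof}
\emph{Step 1: the Laplace transform.} Let $\Theta(u)$ be smooth, equal to $1$ for $u\le u_1$ and to $0$ for $u\ge u_2$. Since $u\to-\infty$ at $\Hp$, it extends smoothly by $1$ to $\{r\ge1\}$. On its support in the interior $\tilde\tau\le u_2<u_\Sigma$. Hence $\Theta\psi$ extends by zero to a smooth function on $\mathcal M\cap\{\tau\ge0\}$ which vanishes for $r$ near $\frac12$. On the support of $\Theta'$ we have $y^{-1}\lesssim1+\tau$, so the derivatives of $\Theta$ grow at most polynomially in $\tau$.

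Let $\omega$ be near the end of the path, with $\Im\omega>C_0+1$. By Lemma \ref{lem:exp},
\[
g(x)\doteq\int_0^\infty\!\!\int_{\Sph}e^{i(\omega\tau-m\varphi)}S\,\Theta\psi\,d\Omega\,d\tau
\]
is $C^2$ on $[-\frac12,\infty)$, and $g,g'$ are bounded. We integrate by parts in $\tau$ and use the symmetry of $\cA_m(\omega)$. This gives $\cL g=f_+$ for $x>0$, and
\[
\cL g=f_-\doteq\int_0^\infty\!\!\int_{\Sph}e^{i(\omega\tau-m\varphi)}S\,[\cT,\Theta]\psi\,d\Omega\,d\tau\qquad\text{for }x<0 .
\]
By \eqref{out}, $y^{-2s}[\cT,\Theta]\psi$ is a combination of $Y\phi$, $\partial_u\phi$, $\partial_{\tilde\varphi}\phi$ and $\phi$. Its coefficients are smooth up to $y=0$ and supported in $\{u_1\le u\le u_2\}$. We use \eqref{phase} and integrate by parts in $u$ and $\tilde\varphi$ to get
\begin{equation}\label{fminus}
f_-=y^{2\kappa}e^{-\lambda/y}\int_{u_1}^{u_2}\!\!\int_{\Sph}(B_1Y\phi+B_0\phi)\,d\Omega\,du .
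\end{equation}
The functions $B_0$, $B_1$ and $\partial_yB_1$ are holomorphic near the whole path, with values in $L^\infty(\cU)$.

\emph{Step 2: computing $g(0)$ from both sides.} In the interior we apply \eqref{green} with
\[
k_-\doteq y^{-\kappa-1/2}e^{\lambda/(2y)}\check w(\lambda/y)=\lambda^{-\kappa-1/2}\check h(\lambda/y).
\]
As $y\to0$ we have $k_-\to\lambda^{-\kappa-1/2}$, and $k_-'$ stays bounded. Since $g$ vanishes near $x=-\frac12$,
\begin{equation}\label{inside}
\lambda^{1/2-\kappa}g(0)=\int_{-1/2}^0k_-f_-\,dx=\int_\cU y^{\kappa_0-1/2}K\,(B_1Y\phi+B_0\phi)\,du\,dy\,d\Omega\doteq J .
\end{equation}

In the exterior we apply \eqref{green} with $k_+$. There is no boundary term at infinity, because $k_+$ and $k_+'$ decay exponentially. To find the term at $x=0$, let $z=\lambda/x$ and
\[
w_*\doteq e^{z/2}z^{-\kappa-1/2}\check h(e^{\pm i\pi}z),
\]
with a sign for which $|\arg(e^{\pm i\pi}z)|\le\pi$. This function solves \eqref{heun}, and letting $x\to0$ gives $\{w_H,w_*\}=-1$. Hence $w_I+\cW w_*$ is a multiple of $w_H$. The contribution of $w_H$ to $k_+$ is exponentially small as $x\to0$. So $k_+\to-\cW\lambda^{-\kappa-1/2}$ with $k_+'$ bounded, and
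\begin{equation}\label{outside}
\fh(\lambda)=\int_0^\infty k_+f_+\,dx=\cW\,\lambda^{1/2-\kappa}g(0).
\end{equation}
Equations \eqref{inside} and \eqref{outside} prove \eqref{id} near the end of the path.

\emph{Step 3: the form of $J$.} Recall that $|y^{\kappa_0}|=y^s$. If $s=0$, the assumption says that $Y\phi\in L^2(\cU)$. Integrating from $y=\frac12$ gives $\phi\in L^2(\cU)$, so $J$ has the form \eqref{J}. If $s\ge1$, we integrate the term containing $Y\phi$ by parts in $y$. The boundary term at $y=0$ vanishes: up to powers of $y$, we have $|\phi|\lesssim e^{2\sigma C_0/y}$ and $|K|\lesssim e^{-2\sigma\Im\omega/y}$. We obtain \eqref{J} with $\mathsf f=y^{\kappa_0-1}\phi\in L^2(\cU)$.

\emph{Step 4: continuation.} For $\Re\lambda>0$, the functions $K$ and $y\partial_yK$ are holomorphic along the path and decay exponentially as $y\to0$, locally uniformly in $\lambda$. Since $\mathsf f\in L^2(\cU)$, the expressions \eqref{J} are holomorphic near every point of the path other than $\omega_0$. So are $\fh$ and $\cW$. By the identity theorem, \eqref{id} holds at all these points. They include all small $\lambda>0$, because the path leaves $\omega_0$ vertically.
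\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that $E[\psi](u_1,u_2)<\infty$. We show that $\fh_m[\psi]=0$.

In \eqref{J} we have $B(\lambda)=B(0)+O(\lambda)$. Proposition \ref{prop:K} therefore bounds $|\cD J(\lambda)|$ by a finite sum of terms
\[
C\int_\cU|\mathsf f|\,N_\lambda(y)\,du\,dy\,d\Omega,\qquad N_\lambda(y)\doteq y^{-1/2}\min\Big(\Big(\frac\lambda y\Big)^{1/2},\frac y\lambda\Big).
\]
We have $\int_0^\infty N_\lambda^2\,dy=\frac32$ and $\int_{\sqrt\lambda}^\infty N_\lambda^2\,dy=\sqrt\lambda$. By the Cauchy--Schwarz inequality, each term is
\[
\lesssim\|\mathsf f\|_{L^2(\cU\cap\{y<\sqrt\lambda\})}+\lambda^{1/4}\|\mathsf f\|_{L^2(\cU)} .
\]
Hence $\cD J(\lambda)\to0$ as $\lambda\to0^+$.

On the other hand, \eqref{id} and \eqref{Winv} give $J=\fh_m[\psi]R+O(\lambda^{1/2})$. It follows that
\[
\fh_m[\psi]\,\lambda^{i\delta}\cD R(\lambda)\to0\qquad\text{as }\lambda\to0^+ .
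\]
The function $\lambda^{i\delta}\cD R$ is an absolutely convergent Fourier series in $\log\lambda$ with period $\pi/\delta$. By \eqref{Dmult}, its coefficient of $\lambda^{-2i\delta}$ is $-3c_0\varrho\ne0$. So it does not tend to zero, and $\fh_m[\psi]=0$. \qed

\section{Asymptotics at the Cauchy horizon}\label{sec:sharp}
In this section we prove Theorem \ref{thm:sharp}.

\subsection{Construction of the solution}
Fix an even $\chi\in C_c^\infty((-3,3))$ with $0\le\chi\le1$ and $\chi=1$ on $[-2,2]$. Consider the contours
\[
\gamma_\pm(t)\doteq\lambda_0\big(it\pm\chi(3t)\big),\qquad\gamma_0(t)\doteq\lambda_0\big(it-|t|\chi(3t)\tan\eta\big),\qquad|t|\le3 .
\]
They coincide for $|t|\ge1$. A factor $\chi(t)$ in an integrand therefore does not obstruct deforming one into another. Note that $\gamma_+\subset\mathcal S$. We define
\begin{equation}\label{packet}
\psi\doteq e^{im\varphi}\int_{\gamma_+}\chi(t)\,\frac{\lambda^{\kappa-1/2}}{\cW}\,e^{-i\omega\tau}\,h(\lambda/x)\,S(\omega,\theta)\,d\lambda ,
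\end{equation}
where $h$ is evaluated on the principal sheet. This prescription is unambiguous for $t\ne0$. By Lemma \ref{lem:jost}, the function $x\mapsto h(\lambda/x)$ extends smoothly across $x=0$, and its derivatives are locally bounded uniformly in $t\neq0$. It is annihilated by $\cL$. Hence $\psi$ is a smooth solution of \eqref{teuk} on $\mathcal M$.

\begin{lemma}
The data of $\psi$ on $\Sigma$ are $O(r^{-n})$ for every $n$, together with all derivatives.
\end{lemma}
\begin{proof}
Let $x\ge1$, so that $\lambda^{\kappa-1/2}h(\lambda/x)=x^{\kappa-1/2}e^{\lambda/(2x)}w_H$. The incoming solution
\[
w_{\rm in}\doteq w\big(2i\omega x;(-\kappa',\kappa,\nu,-\epsilon)\big)
\]
is holomorphic near $\lambda=0$. Its asymptotics show that it is linearly independent of $w_I$. Write
\[
w_H/\cW=\alpha_1w_{\rm in}+\alpha_2w_I .
\]
Then $\alpha_2$ is holomorphic near $\gamma_+$. The coefficient $\alpha_1=1/\{w_{\rm in},w_I\}$ is holomorphic on the \emph{whole} disc $|\lambda|<4\lambda_0$, for $\lambda_0$ small. We move the integral containing $\alpha_1$ to $\gamma_-$.

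The solutions $w_{\rm in}$ and $w_I$ carry the factors $e^{\mp i\omega x}=e^{\mp i\omega_0x}e^{\pm\lambda x/(2\sigma)}$, respectively. The exponents have non-positive real part on the respective contours. By Lemma \ref{lem:jost} and Cauchy's estimates, all $t$-derivatives of the remaining factors are bounded by one fixed power of $x$. So \eqref{nonstat} applies. Derivatives in $\tau$, $x$ and the angles give integrals of the same form.
\end{proof}

\subsection{Reduction to a model integral}
In the interior put $\zeta=\lambda/y$. By \eqref{phase},
\begin{equation}\label{phiint}
\phi=e^{im\tilde\varphi}\int_{\gamma_+}\chi(t)\,\frac{e^{-i\omega u}S}{\cW}\,G\,d\lambda,\qquad
G\doteq e^{i\omega y}y^{-\kappa-1/2}e^{\zeta/2}w^\pm(\zeta),
\end{equation}
where the upper sign is taken for $\Im\lambda<0$, the lower sign for $\Im\lambda>0$, and
\[
w^\pm(\zeta)\doteq e^{\zeta/2}\zeta^{\kappa-1/2}h(e^{\pm i\pi}\zeta)=e^{\mp i\pi(\kappa-1/2)}w(e^{\pm i\pi}\zeta;\bc).
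\]
Both $w^\pm$ solve \eqref{heun} with parameters $\check\bc$, and they have the same leading term as $\zeta\to+\infty$. Hence $w^+-w^-=\mathsf s\,\check w$ for a constant $\mathsf s$, which is holomorphic in $\bc$. For $\lambda>0$ the jump $[G]\doteq G(\lambda-i0)-G(\lambda+i0)$ is therefore
\begin{equation}\label{jump}
[G]=\mathsf s\,\lambda^{-\kappa-1/2}e^{i\omega y}\,\check h(\lambda/y).
\end{equation}

Let $G_0$ be obtained from $G$ by replacing $\bc$ with $\bc_0$ and omitting $e^{i\omega y}$. With $\vartheta\doteq\frac\pi2+\eta$ we use the notation
\[
\int_{\mathcal C}F\,d\lambda\doteq\int_{\infty e^{-i\vartheta}}^0F\,d\lambda+\int_0^{\infty e^{i\vartheta}}F\,d\lambda+\int_0^\infty[F]\,d\lambda .
\]

\begin{lemma}\label{lem:model}
Let $N\doteq s+j+\frac12\in\{\frac32,\frac52\}$. As $y\to0$, uniformly on $\Sph$ and locally uniformly in $u$,
\[
Y^j\phi=e^{i(m\tilde\varphi-\omega_0u)}S_0\int_{\mathcal C}R(\lambda)\,Y^jG_0\,d\lambda+O\big(y^{3/2-N}|\log y|\big).
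\]
The three integrals making up $\int_{\mathcal C}Y^jG_0\,d\lambda$ converge absolutely, with bound $O(y^{1-N})$.
\end{lemma}
\begin{proof}
We apply $Y^j$ under the integral in \eqref{phiint}. For fixed $y$ the integrand is bounded near $\lambda=0$, by Lemma \ref{lem:small} and Proposition \ref{prop:W}. We apply Cauchy's theorem to the upper and lower halves of $\gamma_+$ separately. The result is the integral over $\gamma_0$ plus the integral of the jump over $(0,\lambda_0)$.

Split the integral over $\gamma_0$ with the cut-off $\chi(6t)$. The part containing $1-\chi(6t)$ stays away from $\lambda=0$ and carries the factor $e^{\lambda/y}$ with $\Re\lambda\le0$. By \eqref{nonstat} it is $O(y^n)$ for every $n$. The other part lies on the rays $\arg\lambda=\pm\vartheta$.

Let $|\lambda|\le\lambda_0$. On these rays, and on both sides of the segment $0<\lambda\le y$, we claim that for some $c>0$
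\begin{equation}\label{Ga}
|Y^jG_0|\lesssim y^{-N}e^{-c|\zeta|},\qquad|Y^j(G-G_0)|\lesssim y^{1-N}|\log y|\,e^{-c|\zeta|}.
\end{equation}
For $|\zeta|\le1$ this follows from \eqref{small1}, since $|\epsilon/\zeta|\lesssim y$ and $y^{\kappa_0-\kappa}=1+O(y|\log y|)$. For $|\zeta|\ge1$ we use the expression of $w^\pm$ through $h$. On the rays $|e^\zeta|=e^{-|\zeta|\sin\eta}$, and $(\zeta/y)^{\kappa-\kappa_0}=\exp O(|\zeta|y|\log y|)$. By Lemma \ref{lem:jost}, replacing $\bc$ by $\bc_0$ changes $h$ and $\zeta\partial_\zeta h$ by $O(|\zeta|y)$. This proves \eqref{Ga}.

For $y\le\lambda\le\lambda_0$, formula \eqref{jump}, Lemma \ref{lem:jost} and the identity $Y\check h(\lambda/y)=\lambda^{-1}\zeta^2\check h'(\zeta)$ give
\begin{equation}\label{Gb}
|Y^j[G_0]|\lesssim\lambda^{-N},\qquad|Y^j[G-G_0]|\lesssim\lambda^{1-N}|\log\lambda| .
\end{equation}
The bounds for $G_0$ in \eqref{Ga} and \eqref{Gb} also hold for $|\lambda|>\lambda_0$. This gives the last assertion of the lemma.

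Finally, \eqref{Winv} gives $e^{-i\omega u}S/\cW=e^{-i\omega_0u}S_0R+O(|\lambda|^{1/2})$. Making this replacement and replacing $G$ by $G_0$ costs
\[
\lesssim y^{3/2-N}+\int_y^{\lambda_0}\lambda^{1/2-N}\,d\lambda\lesssim y^{3/2-N}|\log y| .
\]
Removing the cut-off and extending the three integrals to infinity costs $O(1)$.
\end{proof}

\subsection{Evaluation of the model integral}
\begin{lemma}\label{lem:mellin}
For purely imaginary $\beta$,
\begin{equation}\label{mellin}
\int_{\mathcal C}\lambda^{-\beta}\,Y^jG_0\,d\lambda=2\pi i\,\frac{\Gamma(\kappa_0+\beta+j-\frac12)}{\Gamma(\beta+i\delta)\Gamma(\beta-i\delta)}\;y^{\frac12-\kappa_0-\beta-j}.
\end{equation}
\end{lemma}
\begin{proof}
We regard $\kappa_0$ as a free complex parameter and write $\kappa$ for it. By the bounds for $G_0$ in \eqref{Ga} and \eqref{Gb}, with $N=\Re\kappa+j+\frac12$, both sides are holomorphic for $\Re\kappa>\frac12-j$. The case $j=1$ follows from the case $j=0$ by differentiating in $y$ and continuing in $\kappa$. So let $j=0$ and $\Re\kappa>\frac12$. By scaling we may take $y=1$. Put
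\[
\Pi\doteq\Gamma(1+i\delta-\beta)\Gamma(1-i\delta-\beta),\qquad Q\doteq\frac{2i}\pi\,\Pi\,\Gamma(\kappa+\beta-\tfrac12).
\]

Rotate the two rays to $\lambda=e^{\mp i\pi}t$, $t>0$. There $G_0=e^{\mp i\pi(\kappa-1/2)}e^{-t/2}t^{-1/2}W_{\kappa,i\delta}(t)$. By \eqref{whit1} and the reflection formula, the rays contribute
\[
\frac{2i\cos\pi(\beta-\kappa)\,\Pi}{\Gamma(\frac32-\beta-\kappa)}=-Q\cos\pi(\kappa-\beta)\cos\pi(\kappa+\beta).
\]

Next compare the coefficients of $\zeta^{i\delta}$ in $w^+-w^-=\mathsf s\check w$ as $\zeta\to0$. This gives $2i\cos\pi(i\delta-\kappa)C_+(\kappa)=\mathsf s\,C_+(-\kappa)$, that is,
\[
\mathsf s=\frac{2\pi i}{\Gamma(\frac12+i\delta-\kappa)\Gamma(\frac12-i\delta-\kappa)} .
\]
Since $[G_0](t)=\mathsf s\,e^{t/2}t^{-1/2}W_{-\kappa,i\delta}(t)$, formula \eqref{whit2} shows that the jump contributes
\[
Q\cos\pi(\kappa-i\delta)\cos\pi(\kappa+i\delta).
\]
The sum of the two contributions is $Q\sin\pi(\beta+i\delta)\sin\pi(\beta-i\delta)$. The reflection formula turns this into \eqref{mellin}.
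\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The series for $R$ converges uniformly and geometrically in $|\arg\lambda|\le\vartheta$. We insert it in Lemma \ref{lem:model} and integrate term by term using \eqref{mellin}. The term $n=0$ vanishes, since $\beta_0=i\delta$ and $1/\Gamma(0)=0$. We obtain \eqref{asymp} with the absolutely convergent series
\[
P(t)=2\pi i\,c_0\sum_{n\ge1}\varrho^n\,\frac{\Gamma(\kappa_0+\beta_n+j-\frac12)}{\Gamma\big(2(n+1)i\delta\big)\,\Gamma(2ni\delta)}\,e^{-2in\delta t}.
\]
Every coefficient is non-zero, so $P\not\equiv0$.
\end{proof}

\section{Remarks on other data and on linearized gravity}\label{sec:rem}

\subsection{Other classes of data}
The restriction to data supported outside the black hole does not matter for genericity.

\begin{corollary}
Let $X$ be a Fr\'echet space of data on $\Sigma$ for which the solution map $X\to H^1_{\rm loc}(\cR)$ is continuous.
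\begin{enumerate}
\item If $X$ contains a datum as in Theorem \ref{thm:main} with $\fh_m\neq0$, then for a residual set of data in $X$ we have $E[\psi](u_1,u_2)=\infty$ for all $u_1<u_2<u_\Sigma$.
\item If $X$ contains the data of Theorem \ref{thm:sharp}, then for a residual set of data in $X$ the function $y^{s+j-1}Y^j\phi$ is not square integrable near any point of $\CH$.
\end{enumerate}
\end{corollary}
\begin{proof}
For rational $u_1,u_2$ and $n\in\mathbb N$, the set $\{E[\psi](u_1,u_2)\le n\}$ is closed by Fatou's lemma. It lies in a proper linear subspace of $X$, so it has empty interior. The union of these sets is meagre. For the second claim we argue in the same way with a countable base of neighborhoods of the points of $\CH$.
\end{proof}

Both parts apply to the Schwartz class and to all polynomially weighted Sobolev spaces of finite energy data.

\subsection{The linearized Einstein equations}
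Let $a=1$ and $s=2$. We recall the construction of metric perturbations from a Hertz potential \cite{Wa}, in the outgoing radiation gauge \cite{KSFKP}. There is a frame-covariant, real-linear differential operator of second order which maps each solution $\phi$ of the spin $+2$ Teukolsky equation to a real solution $\dot g$ of the linearized vacuum equations. Up to a non-zero normalization, the gauge-invariant curvature component of $\dot g$ in the Kinnersley frame is
\begin{equation}\label{hertz}
\dot\Psi_0=12M\,\partial_v\phi+\mathcal Q\bar\phi ,
\end{equation}
where $\mathcal Q$ is a fourth order operator commuting with $\partial_\varphi$.

\begin{corollary}
On extremal Kerr there is a smooth solution $\dot g$ of the linearized Einstein vacuum equations in $\cR$, with data compactly supported in $\Sigma\cap\{r>1\}$, such that $y\dot\Psi_0\notin L^2(\cU\cap\cR)$ for all $u_1<u_2<u_\Sigma$. In particular, for every $\alpha<\frac32$ the function $y^\alpha\dot\Psi_0$ is unbounded near each sphere of $\CH$.
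\end{corollary}
\begin{proof}
Take $\psi$ as in Theorem \ref{thm:main}, proportional to $e^{im\varphi}$ and with $\fh_m[\psi]\ne0$. Let $\dot g$ be the associated perturbation. Equation \eqref{teuk} gives
\[
F_\omega[\partial_v\psi]+i\omega F_\omega[\psi]=-(A_0-i\omega A_1-\omega^2A_2)\psi_0 .
\]
The projection of the right-hand side onto $S$ is $\cL$ applied to a function with compact support in $(0,\infty)$. By \eqref{green} it does not contribute to $\fh(\lambda)$. Letting $\lambda\to0$, we get $\fh_m[\partial_v\psi]=-i\omega_0\fh_m[\psi]\ne0$. So Theorem \ref{thm:main} applies to the first term in \eqref{hertz}. The second term has azimuthal number $-m$ and is orthogonal to the first on each sphere.
\end{proof}

\appendix
\section{}
\subsection{The equation in outgoing coordinates}
In the interior, changing variables in \eqref{teuk} gives
\begin{equation}\label{out}
y^{-2s}\cT\psi=x^2Y^2\phi+2\big[(1+s)x-(r^2+a^2)\partial_u-a\partial_{\tilde\varphi}\big]Y\phi-(2+4s)r\partial_u\phi+(s^2+s-\cA)\phi ,
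\end{equation}
where $\partial_u,\partial_{\tilde\varphi}$ replace $\partial_v,\partial_\varphi$ in $\cA$. From \eqref{tau} and \eqref{param} we also have
\begin{equation}\label{phase}
y^{2s}e^{i(\omega\tau-m\varphi)}=y^{2\kappa}e^{-\lambda/y}e^{-i\omega y}e^{i(\omega u-m\tilde\varphi)} .
\end{equation}

\subsection{Whittaker functions}
Let $\delta>0$. By \cite[13.14.2, 13.14.33]{DLMF},
\begin{equation}\label{whit0}
z^{-1/2}W_{\kappa,i\delta}(z)=C_+(\kappa)z^{i\delta}m_+(z)+C_-(\kappa)z^{-i\delta}m_-(z),
\end{equation}
where $m_\pm$ are entire and $m_\pm(0)=1$. Let $\Re\beta=0$ and $\Pi=\Gamma(1+i\delta-\beta)\Gamma(1-i\delta-\beta)$. By \cite[13.23.4, 13.23.5]{DLMF},
\begin{align}
\int_0^\infty e^{-t/2}t^{-\beta-1/2}W_{\kappa,i\delta}(t)\,dt&=\frac{\Pi}{\Gamma(\frac32-\beta-\kappa)},\label{whit1}\\
\int_0^\infty e^{t/2}t^{-\beta-1/2}W_{-\kappa,i\delta}(t)\,dt&=\frac{\Pi\,\Gamma(\kappa+\beta-\frac12)}{\Gamma(\frac12+i\delta+\kappa)\Gamma(\frac12-i\delta+\kappa)}\qquad(\Re\kappa>\tfrac12).\label{whit2}
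\end{align}

\subsection{Basic inequalities}
Suppose that $\ddot Z+\delta^2Z=VZ+F$ on an interval $I$ containing $t_0$. Gr\"onwall's lemma, applied to $(|\dot Z|^2+\delta^2|Z|^2)^{1/2}$, gives
\begin{equation}\label{gron}
\sup_I\big(|Z|+|\dot Z|\big)\lesssim_\delta e^{\|V\|_{L^1(I)}/\delta}\big(|Z(t_0)|+|\dot Z(t_0)|+\|F\|_{L^1(I)}\big).
\end{equation}

Next let $A(t,\xi)$, $\xi\geq1$, be smooth in $t$ and supported in a fixed compact set of $t$. Suppose that $|\partial_t^nA|\le C_n\xi^B$ with $B$ independent of $n$. Let $\gamma$ be smooth near that set, with $\gamma'\ne0$ and $\Re\gamma\le0$. Repeated integration by parts gives
\begin{equation}\label{nonstat}
\int e^{\xi\gamma(t)}A(t,\xi)\,dt=O(\xi^{-n})\qquad\text{for every }n .
\end{equation}

\end{document}
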